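\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\setA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\s}{\mathbf s}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{Stretched exponential sequences that are pointwise good}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sequence of integers is pointwise good if the ergodic averages along it converge almost everywhere in every dynamical system. Sequences that are close to lacunary are never good, and the fastest good sequences known that come from a smooth formula are $\fl{\exp((\log n)^c)}$ with $1<c<8/7$. We prove that $\fl{\exp(n^t)}$ is pointwise good for $L^p$, $p>3/2$, for almost every $t\in(0,1)$. For the mean ergodic theorem our method covers regular growth rates arbitrarily close to exponential. The proof rests on a projection theorem for the moment curve whose constants do not depend on the dimension.
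\end{abstract}

\tableofcontents

\section{Introduction and main results}

We write
\[
[N]=\{1,2,\dots,N\},\qquad e(y)=e^{2\pi iy}.
\]
Let $(X,\Sigma,\mu,T)$ be a probability preserving system. For $f\in L^1$, let $f^*$ be the limit of its Birkhoff averages. How fast can a sequence $(a_n)$ grow if the averages $\frac1N\sum_{n\in[N]}f(T^{a_n}x)$ are still to converge almost everywhere? Exponential growth is too fast. Bellow \cite{Bellow} proved divergence along lacunary sequences, and Akcoglu et al.\ \cite{ABJLRW} proved that they are \emph{strong sweeping out}: in every aperiodic system there are sets of arbitrarily small measure whose averages have upper limit $1$ and lower limit $0$ almost everywhere. Following work of Jones and Wierdl \cite{JW}, Mondal, Roy and Wierdl \cite{MRW} proved the same whenever $a_{n+1}/a_n\ge1+(\log\log n)^{-b}$ with $b<1$.

Our first theorem goes in the other direction.

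\begin{thm}[Convergence at stretched exponential times]\label{thm:1}
Lebesgue almost every $t\in(0,1)$ has the following property. In every system $(X,\Sigma,\mu,T)$, and for every $f\in L^p$ with $p>3/2$,
\[
\lim_{N\to\infty}\frac1N\sum_{n\in[N]}f\big(T^{\fl{\exp(n^t)}}x\big)=f^*(x)\qquad\text{for almost every }x.
\]
\end{thm}

\begin{defn}[Pointwise good and ergodic sequences]
A sequence $(a_n)$ of positive integers is \emph{pointwise good} for $L^p$ if its averages converge almost everywhere for every system and every $f\in L^p$. It is \emph{ergodic} if they converge to $f^*$ in norm for every system and every $f\in L^2$.
\end{defn}

Sequences of polynomial growth are well understood, through the work of Bourgain \cite{Bourgain} on polynomials and of Boshernitzan, Kolesnik, Quas and Wierdl \cite{BKQW} on Hardy fields. Faster good sequences can be assembled from long blocks of consecutive integers \cite{BL}. They can also be generated by infinitely many independent random choices: in this way Jones, Lacey and Wierdl \cite{JLW} obtained good sequences for $L^2$ with $a_{n+1}/a_n\ge1+(\log n)^{-1-\eta}$.

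Much less is known about $\fl{a(n)}$ when $a$ is a smooth function of superpolynomial growth. The first pointwise result is recent. Daskalakis, Mirek and Wierdl \cite{DMW} proved that $\fl{\exp((\log n)^c)}$ is pointwise good for $L^p$, $p>1$, when $1<c<8/7$. Their tool is Vinogradov's method, which gives uniform distribution for $c<3/2$ (Karatsuba \cite{Kar}, Br\"udern and Perelli \cite{BP}) and is not known to reach further. As far as we know, no sequence $\fl{\exp(n^t)}$ was previously known to be ergodic, even in the sense of an existence statement. On the other hand, the theorem of \cite{DMW} applies to named sequences and to all $p>1$, and ours does not.

The order of the quantifiers in Theorem~\ref{thm:1} matters. For a \emph{fixed} $\theta\ne0$, Koksma's metric method \cite{Koksma} shows that $\theta\exp(n^t)$ is uniformly distributed modulo $1$ for almost every $t$. An ergodic theorem needs one exceptional set for \emph{all} $\theta$. At time $N$ there are about $a_N$ essentially different frequencies $\theta$, and only about $a_N$ essentially different values of $t$ near a given one.

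Our second theorem deals with other rates of growth.

\begin{defn}[Admissible functions]
A positive function $g$ is \emph{admissible} if $g(y)/y\to0$ and, for some $\alpha>0$ and all large $y$, $g$ is continuously differentiable with $\alpha g(y)\le yg'(y)\le g(y)$.
\end{defn}

Examples, for large $y$, are $\sqrt y$, $y\exp(-(\log y)^{2/3})$, $y/\log y$ and $y/\log\log\log y$.

\begin{thm}[Growth rates up to exponential]\label{thm:2}
Let $g$ be admissible. The following hold for almost every $t>0$.
\begin{enumerate}
\item[(a)] The sequence $\fl{e^{tg(n)}}$ is ergodic, and $\theta e^{tg(n)}$ is uniformly distributed modulo $1$ for every real $\theta\ne0$.
\item[(b)] Suppose that $g(y)\le y\exp(-\eta(\log y)^b)$ for large $y$, where $\eta>0$ and $1/2<b\le1$. Then $\fl{e^{tg(n)}}$ is pointwise good for $L^p$ whenever $p>1+\frac1{2b}$.
\end{enumerate}
\end{thm}

The condition $g(y)/y\to0$ cannot be dropped from (a), since no lacunary sequence is ergodic \cite{ET}. Some further restriction is needed in (b). Indeed, for $g(y)=y/(\log\log y)^{1/2}$ the sequences in (a) are strong sweeping out by \cite{MRW}.

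Both theorems follow from one estimate. Write $a_t(y)=e^{\phi(y,t)}$, where either
\begin{align}
\phi(y,t)&=y^t,&&0<t<1,&\ell(N)&=\log N,\qquad\text{or}\tag{F1}\label{F1}\\
\phi(y,t)&=tg(y),&&t>0,&\ell(N)&=\log(N/g(N)),\tag{F2}\label{F2}
\end{align}
with $g$ admissible.

\begin{thm}[Exponential sums, uniformly in the frequency]\label{thm:3}
In either family, for almost every $t$, every $\gamma>0$ and all large $N$,
\[
\sup_{|\theta|\le N}\Big|\sum_{n\in[N]}e(\theta a_t(n))-\#\{n\in[N]:|\theta|a_t(n)\le1\}\Big|\le N\ell(N)^{-1+\gamma}.
\]
\end{thm}

This estimate is deduced from a geometric statement. Let $\mathcal P_r$ be the set of polynomials of degree at most $r$ with coefficients in $[-1,1]$. We identify it with $[-1,1]^{r+1}$.

\begin{thm}[Projections in high dimension]\label{thm:4}
There is an absolute constant $A\ge1000$ with the following property. Let $r\ge A$ and $\sigma\ge r^A$. Let $\nu$ be a finitely supported positive measure on $\mathcal P_r$, of mass at most $1$, which gives mass at most $e^{-A\sigma}$ to every cube of side $e^{-\sigma/A}$. Then for all $x\in[0,1]$ outside a set of measure at most $e^{-\sigma/(Ar)}$,
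\[
\Big|\int e(\theta P(x))\,d\nu(P)\Big|\le e^{-\sigma/(Ar)}\qquad\text{whenever } e^{0.99\sigma}\le|\theta|\le e^{\sigma}.
\]
\end{thm}

In a fixed dimension, the projections $P\mapsto P(x)$ and $P\mapsto(P(x),P'(x))$ are covered by the restricted projection theorem of Gan, Guo and Wang \cite{GGW}, which is proved by decoupling; see also Zahl \cite{Zahl} and Jeon and Oh \cite{JO}. We have to let $r$ grow almost like $\log N$. So we need the condition on $\sigma$ to be mild, and the exponent to be as large as a constant times $\sigma/r$. Our proof is elementary and does not use these results.

\section{Proof of the main results}

For a finite set $S$ and positive weights $\omega(n)$, we denote plain and weighted averages by
\[
\setA_{n\in S}f_n=\frac1{\#S}\sum_{n\in S}f_n,\qquad
\setA^\omega_{n\in S}f_n=\frac{\sum_{n\in S}\omega(n)f_n}{\sum_{n\in S}\omega(n)}.
\]

Here is the plan. As in Vinogradov's method, we raise the exponential sum to a high power $m$. The result is the Fourier transform of the distribution of $a_t(n_1)+\dots+a_t(n_m)$. On a short interval of $t$, this sum is essentially a polynomial in $t$, and Theorem~\ref{thm:4} applies.

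To prove Theorem~\ref{thm:4}, we observe that bad frequencies at many nearby points $x$ force the pair $(P(x),P'(x))$ to be concentrated on a small set. We rule this out by following the information carried by the digits of the Taylor coefficients of $P$. The only geometric input is a form of Kaufman's transversality argument \cite{Kaufman}. Working with information at a single typical point is in the spirit of Lutz and Stull \cite{LS}. The use of a local product structure is reminiscent of the high entropy method of Einsiedler and Katok \cite{EK}.

We begin with two lemmas. Until the end of the proof of Theorem~\ref{thm:4}, implied constants are absolute, $r$ is sufficiently large, and
\[
w=1000,\qquad n=r^{10},\qquad \mathcal G=\{\s=(s_0,\dots,s_r)\in\mathbb Z^{r+1}:|s_j|\le4rn\}.
\]
Let $\e_0,\dots,\e_r$ be the unit vectors, $\one_{\ge k}=\sum_{j\ge k}\e_j$ and $\one=\one_{\ge0}$. Put
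\[
\s(l,u)=(l,\ l-u,\ \dots,\ l-ru),\qquad \partial_jH(\s)=H(\s+\e_j)-H(\s).
\]
The first lemma is combinatorial. In its application, $H(\s)$ will be the information in the first $s_j$ digits of the $j$th Taylor coefficient, for all $j$ together.

\begin{lem}\label{lem:1}
Let $I\ge1$, and suppose that $H:\mathcal G\to[0,\infty)$ has the following properties.
\begin{enumerate}
\item[(i)] $0\le\partial_jH\le1$, and $\partial_jH(\s)$ is nonincreasing in $s_k$ for each $k\neq j$.
\item[(ii)] $\partial_jH(\s)\le1/n$ if $s_j<0$.
\item[(iii)] $H(\s(2n,n))\le2.6n$ and $H(\lceil n/w\rceil\one)\ge wn$.
\item[(iv)] For all but at most $w^2I$ values $v\in[n]$, the following holds for all but at most $w^2I$ pairs $(j,l)$ with $0\le j<r$ and $|l|\le3n$. If $\s=\s(l,v)+w\one_{\ge j+2}$, then
\[
H(\s+w\e_j)-H(\s)\le w-2\quad\Longrightarrow\quad\partial_{j+1}H(\s+w\e_j)\le1/n.
\]
\end{enumerate}
Then $I>c_0n/r$, where $c_0\in(0,1)$ is an absolute constant.
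\end{lem}

\begin{proof}
Put $F(l,u)=H(\s(l,u))$ and $\mathcal L=[2n+w]$.

\smallskip
\emph{Step 1: near most of the points $\s(l,u)$, the function $H$ is almost additive.}
Let $W=4rw$ and $V=2W$. For $k\in[r]$, put
\[
D_k^+(l,u)=H(\s(l,u)+V\one_{\ge k})-F(l,u),\qquad
D_k^-(l,u)=F(l,u)-H(\s(l,u)-V\one_{\ge k}).
\]
These numbers lie in $[0,rV]$. We pass from $\s(l,u)$ to $\s(l,u-V)$ by adding $V\one_{\ge k}$ for $k=1,\dots,r$ in turn. Just before the $k$th addition, the current point is at most $\s(l+(k-1)V,u)$, with equality in the coordinates $j\ge k$. So (i) gives the first of the inequalities
\begin{align*}
F(l,u-V)-F(l,u)&\ge\sum_{k\in[r]}D_k^+(l+(k-1)V,u),\\
F(l,u)-F(l,u+V)&\le\sum_{k\in[r]}D_k^-(l-(k-1)V,u).
\end{align*}
The second follows in the same way, by subtracting instead of adding. Define
\[
\Gamma(l,u)=\sum_{k\in[r]}\big(D_k^+(l-W,u)-D_k^-(l+W,u)\big).
\]
Every term is nonnegative by (i). Shifting $l$ by at most $rV$ changes $\sum_{l\in\mathcal L}D_k^\pm(l,u)$ by $O(r^2V^2)$. Hence
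\[
\sum_{l\in\mathcal L}\Gamma(l,u)\le\sum_{l\in\mathcal L}\big(F(l,u-V)-2F(l,u)+F(l,u+V)\big)+O(r^5).
\]
For each $l$, the sum of these second differences over $u\in[n]$ telescopes to $O(r^2V^2)$. Thus the sum of $\Gamma$ over $\mathcal L\times[n]$ is $O(nr^5)$. Put $\rho=1/(4r^2)$, and call $(l,u)$ \emph{regular} if $\Gamma(l,u)\le\rho$. There are $O(nr^7)$ irregular pairs.

Fix a regular pair. Consider the box $\|\s-\s(l,u)\|_\infty\le W$, whose lowest corner is $\mathbf b=\s(l-W,u)$. By the \emph{digit} $(j,b)$ we mean the step of the $j$th coordinate from $l-ju+b-1$ to $l-ju+b$. Its \emph{rate} is the increment of $H$ in this step when the other coordinates equal those of $\mathbf b$. If $\mathbf y,\mathbf z\ge0$ are supported on $\{j<k\}$ and $\{j\ge k\}$ respectively, then by (i)
\[
H(\mathbf b+\mathbf y)+H(\mathbf b+\mathbf z)-H(\mathbf b)-H(\mathbf b+\mathbf y+\mathbf z)
\]
is nonnegative and nondecreasing in $\mathbf y$ and $\mathbf z$. Within the box it is therefore at most the $k$th term of $\Gamma(l,u)$. Raising the coordinates one after another, we see that the sum of the rates of the digits between $\mathbf b$ and $\s$ exceeds $H(\s)-H(\mathbf b)$ by an amount in $[0,\rho]$. Consequently, for $\s\le\s'$ in the box,
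\begin{equation}\label{eq:add}
\big|H(\s')-H(\s)-(\text{sum of the rates of the digits between $\s$ and $\s'$})\big|\le\rho.
\end{equation}

\smallskip
\emph{Step 2: a weighted count of missing information.}
Define
\begin{align*}
d_0(l,u)&=1-\partial_0H(\s(l-1,u))&&(0<l\le2n),\\
d_1(l,u)&=1-\partial_1H(\s(l-1,u)+\e_0)&&(u<l\le2n).
\end{align*}
Let both be zero for all other $l$, and put $d=d_0+d_1$. We claim that, for $2\le u\le n$,
\begin{equation}\label{eq:transfer}
d(l,u)\le d_0(l,u-1)+d_1(l-1,u-1).
\end{equation}
If $l\le u$, this is immediate from (i). If $u<l\le2n$, write $\s=\s(l-1,u)$, so that $d(l,u)=2-\partial_0H(\s+\e_1)-\partial_1H(\s)$. Now $\s(l-1,u-1)\ge\s+\e_1$ with equality in coordinate $0$, and $\s(l-2,u-1)+\e_0\ge\s$ with equality in coordinate $1$. So (i) again gives \eqref{eq:transfer}.

Put
\[
\chi(l,u)=\max\Big(0,1-\frac{F(l,u)}{wn}\Big),\qquad
\bar d(l,u)=\frac1w\sum_{i=0}^{w-1}d(l-i,u),\qquad
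\Phi(u)=\sum_{l\in\mathcal L}\bar d(l,u)\chi(l,u).
\]
The function $\chi$ is nonincreasing in $l$ and nondecreasing in $u$. By (iii), we have $\sum_ld(l,n)\ge3n-F(2n,n)\ge0.4n$, and $\chi(l,n)\ge0.99$ on $\mathcal L$. Hence $\Phi(n)\ge0.39n$. Also by (iii), $\chi(l,2w)=0$ for $l\ge\lceil n/w\rceil+2wr$. Hence $\Phi(2w)\le0.01n$. Finally, \eqref{eq:transfer} and the monotonicity of $\chi$ in $l$ give $\Phi(u-1)\ge\sum_l\bar d(l,u)\chi(l,u-1)$. It follows that
\begin{equation}\label{eq:drop}
0.38n\le\sum_{2w<u\le n}\ \sum_{l\in\mathcal L}\bar d(l,u)\big(\chi(l,u)-\chi(l,u-1)\big).
\end{equation}

\smallskip
\emph{Step 3: an upper bound for this sum.}
Note that $0\le\bar d\le2$. Three kinds of terms are easy to estimate.
\begin{itemize}
\item The terms with $\bar d(l,u)\le8/w$ contribute at most $24n/w$, by telescoping in $u$.
\item The irregular pairs contribute $O(r^9)$, since $F(l,u-1)-F(l,u)\le r^2$.
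\item There are $O(I)$ values $u$ for which $[u-w-1,u]$ contains an exceptional $v$ from (iv). Since $\chi(l,u-1)\ge\chi(l+r,u)$, each such $u$ contributes at most $2r$, by telescoping in $l$.
\end{itemize}

Let $(l,u)$ be one of the remaining pairs. The \emph{window} $[j,b]$ consists of the digits $(j,b')$ with $b-w<b'\le b$. Call it \emph{poor} if their rates add up to at most $w-3$. Since $\bar d(l,u)>8/w$, it follows from \eqref{eq:add} that $[j_0,0]$ is poor for $j_0=0$ or $j_0=1$.

Let $0\le j<r$ and $0\le b\le r$. To each $b'$ with $b-w<b'\le b+2$ we attach
\[
v=u+b-w-b'+1\in[u-w-1,u],\qquad l'=l+b-w-j(u-v).
\]
Call $[j,b]$ \emph{blocked} if, for one of these $b'$, the pair $(j,l')$ is exceptional for $v$ in (iv). For fixed $u$, this property depends only on $(j,l+b)$, and it holds for $O(I)$ values of $(j,l+b)$.

The point $\s=\s(l',v)+w\one_{\ge j+2}$ lies in our box. Adding $w\e_j$ to it crosses exactly the window $[j,b]$, and then adding $\e_{j+1}$ crosses the digit $(j+1,b')$. So (iv) and \eqref{eq:add} give the following rule.
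\begin{quote}
If $[j,b]$ is poor and not blocked, then all the digits $(j+1,b')$ with $b-w<b'\le b+2$ have rate at most $2\rho$. In particular, $[j+1,b]$, $[j+1,b+1]$ and $[j+1,b+2]$ are poor.
\end{quote}

The digits between $\s(l,u)$ and $\s(l,u-1)$ are the $(j,b)$ with $1\le b\le j\le r$. For such a digit with $j\ge2$, consider the chain of windows
\[
[\,i,\ \min(2(i-j_0),b)\,],\qquad j_0\le i<j.
\]
If none of them is blocked, the rule shows that $(j,b)$ has rate at most $2\rho$, because $b\le2(j-j_0)$. If $j(u-1)>3n$, the same bound follows from (ii). Let $B(l,u)$ be the number of digits with $j\ge2$ to which neither argument applies. By \eqref{eq:add},
\[
F(l,u-1)-F(l,u)\le1+2\rho r^2+\rho+B(l,u)\le2+B(l,u).
\]
For fixed $u,j_0,j,b$, the chain contains a blocked window for only $O(I)$ values of $l$. Therefore
\[
\sum_u\sum_lB(l,u)=O\Big(I\sum_{u\in[n]}\min(r,n/u)^2\Big)=O(Irn).
\]
So the remaining pairs contribute at most $12n/w+O(rI)$ to \eqref{eq:drop}.

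Altogether, $0.38n\le0.036n+O(r^9)+O(rI)$. Since $n=r^{10}$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:2}
Let $R\ge e^{n^5}$ be an integer. Let $\nu$ be a finitely supported positive measure on $\mathcal P_r$, of mass at most $1$, which gives mass at most $R^{-2wn}$ to every cube of side $R^{-n/(2w)}$. For $x\in[0,1)$, partition $\mathcal P_r$ according to the value of
\[
\big(\fl{R^{2n}P(x)},\ \fl{R^nP'(x)}\big),
\]
and let $\mathcal E_x$ be the union of the classes of mass at least $R^{-5n/2}$. Then
\[
\int_0^1\nu(\mathcal E_x)\,dx\le R^{-c_0n/r}.
\]
\end{lem}

\begin{proof}
Put $I=c_0n/r$, and suppose that the integral exceeds $R^{-I}$. Let $(x,P)$ be a random pair whose law $\PP$ is the normalized restriction of $dx\times\nu$ to $\{P\in\mathcal E_x\}$. We shall construct a function $H$ that contradicts Lemma~\ref{lem:1}.

\smallskip
\emph{Step 1: a typical sample.}
Let $Y$ and $Z$ be random variables, with $Y$ discrete. Write $\PP(Y|Z)$ for the conditional probability of the value that $Y$ actually takes, and put $\iota(Y|Z)=-\log_R\PP(Y|Z)$. Let $\Lambda=e^{r^3}$. If $q(y|Z)\ge0$ and $\sum_yq(y|Z)\le1$, then $q(Y|Z)/\PP(Y|Z)$ has expectation at most $1$. So, outside an event of probability at most $1/\Lambda$,
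\begin{equation}\label{eq:markov}
q(Y|Z)\le\Lambda\,\PP(Y|Z).
\end{equation}
Let $\mu_x$ be the law of $P$ given $x$. Outside an event of probability at most $1/\Lambda$, we have $\nu(\mathcal E_x)\ge R^{-I}/\Lambda$, and hence
\begin{equation}\label{eq:dom}
\mu_x\le\Lambda R^I\nu.
\end{equation}
The instances of \eqref{eq:markov} used below are indexed by at most two points of $\mathcal G$ and a bounded number of integers of size $O(n)$. There are fewer than $e^{r^2}$ of them. We can therefore fix a sample $(x,P)$ at which all of them hold, together with \eqref{eq:dom}.

Put $\varepsilon=\log_R\Lambda\le r^3n^{-5}$, and write $a\preceq b$ for $a\le b+O(\varepsilon)$. Taking $q$ uniform, and then $q(y)=\PP(Y=y|Z)$, we obtain
\begin{gather}
\iota(Y|Z)\preceq\log_Rm\quad\text{if $Y$ has at most $m$ possible values given $Z$},\label{eq:count}\\
\iota(Y|Z,Z')\preceq\iota(Y|Z).\label{eq:cond}
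\end{gather}

\smallskip
\emph{Step 2: properties (i)--(iii).}
Let $c_j(P,y)=P^{(j)}(y)/j!$. Then $|c_j|\le2^{r+1}$ for $y\in[0,1]$. Put
\[
X_y(\s)=\big(\fl{R^{s_j}c_j(P,y)}\big)_{0\le j\le r},\qquad H_0(\s)=\iota(X_x(\s)\,|\,x).
\]
Since $R$ is an integer, $X_y(\s+\e_j)$ determines $X_y(\s)$, and
\[
\partial_jH_0(\s)=\iota\big(\fl{R^{s_j+1}c_j(P,x)}\,\big|\,x,X_x(\s)\big).
\]
By \eqref{eq:count} and \eqref{eq:cond},
\begin{equation}\label{eq:approx}
0\le\partial_jH_0\preceq1,\qquad\partial_k\partial_jH_0\preceq0\quad(k\ne j),\qquad\partial_jH_0(\s)\preceq0\quad(s_j<0).
\end{equation}
The set $\mathcal E_x$ consists of at most $R^{5n/2}$ classes, and the coordinates $j\ge2$ of $\s(2n,n)$ are nonpositive. So $H_0(\s(2n,n))\preceq5n/2$. A level set of $X_x(\lceil n/w\rceil\one)$ lies in a cube of side $2^{r+2}R^{-n/w}\le R^{-n/(2w)}$. So \eqref{eq:dom} gives $H_0(\lceil n/w\rceil\one)\succeq2wn-I$.

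To remove the errors in \eqref{eq:approx}, put $\tau(\s)=\sum_j(4rn-s_j)$ and $\tau_0=\max_{\mathcal G}\tau$, and define
\[
H=\frac{H_0+C\varepsilon(\tau_0^2-\tau^2)}{1+4C\varepsilon\tau_0}
\]
with a large absolute constant $C$. Then $H$ satisfies (i) exactly, and $|H-H_0|=O(\varepsilon\tau_0^2)=O(n^{-2})$. So (ii) and (iii) hold as well.

\smallskip
\emph{Step 3: the exceptions in (iv).}
For $0\le v\le2n$, put $x_v=R^{-v}\fl{R^vx}$ and $\kappa(v)=v-\iota(x_v|P)$. We have $\kappa(0)=0$, and $\kappa(v)\preceq\kappa(v')$ for $v\le v'$ by \eqref{eq:count}. The joint probability of $(x_v,P)$ is at most $R^{I-v}\nu(\{P\})$, while $\nu(\{P\})\le\Lambda\PP(P)$ by \eqref{eq:markov}. Hence $\kappa(v)\preceq I$. Declare $v\in[n]$ exceptional if
\[
\kappa(v+w-1)-\kappa(v)>1/4.
\]
By telescoping, each residue class modulo $w-1$ contains at most $5I$ exceptional values.

Fix a nonexceptional $v$, and let $\mu^v$ be the law of $P$ given $x_v$. Suppose that $Q^*\subset Q$ are the atoms containing $P$ in two nested partitions that depend only on $x$. Applying \eqref{eq:markov} with $Z=(x,Q)$ and $q=\mu^v(\cdot\,|Q)$ gives
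\begin{equation}\label{eq:ratio}
\log_R\frac{\mu_x(Q)}{\mu^v(Q)}\preceq\log_R\frac{\mu_x(Q^*)}{\mu^v(Q^*)}.
\end{equation}
Let $Q(\s)$ be the level set of $X_{x_v}(\s)$ containing $P$, and put
\[
h(\s)=\log_R\frac{\mu_x(Q(\s))}{\mu^v(Q(\s))}.
\]
By \eqref{eq:ratio}, $0\preceq h(\s)\preceq h(\s')$ for $\s\le\s'$. By \eqref{eq:markov}, $\nu(Q(\s))\le\Lambda\mu^v(Q(\s))$, so \eqref{eq:dom} gives $h\preceq I$. Declare $(j,l)$ exceptional if
\[
h\big(\s(l,v)+w\one_{\ge j}\big)-h\big(\s(l,v)+w\one_{\ge j+2}\big)>1/4.
\]
Once the parity of $j$ and the residue of $l$ modulo $w$ are fixed, these differences are increments of $h$ over nonoverlapping parts of one increasing chain in $\mathcal G$. So there are at most $10wI$ exceptional pairs.

\smallskip
\emph{Step 4: the implication in (iv).}
Let $(j,l)$ be nonexceptional. Put
\[
\s=\s(l,v)+w\one_{\ge j+2},\qquad\s^*=\s(l,v)+w\one_{\ge j},\qquad Q=Q(\s).
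\]
In both vectors, each coordinate exceeds the next by at most $v$. So if $|y-y'|\le R^{-v}$, Taylor's formula shows that every polynomial $D$ of degree at most $r$ satisfies
\begin{equation}\label{eq:taylor}
\max_kR^{s_k}|c_k(D,y')|\le2^{r+1}\max_kR^{s_k}|c_k(D,y)|,
\end{equation}
and likewise with $\s^*$.

In each level set of $X_{x_v}(\s^*)$ choose a representative, depending only on $x_v$. Let $\widehat G$ denote the representative of the polynomial $G$, and put
\[
Y_1(G)=\fl{R^{s_j+w}c_j(\widehat G,x)},\qquad Y_2(G)=\fl{R^{s_{j+1}+1}c_{j+1}(\widehat G,x)},
\]
\[
Q_1=\{G\in Q:Y_1(G)=Y_1(P)\},\qquad Q_2=\{G\in Q_1:Y_2(G)=Y_2(P)\}.
\]
Given $x$, it follows from \eqref{eq:taylor} that $Q$ and $X_x(\s)$ determine each other up to $2^{O(r^2)}$ possibilities. The same holds for $Q_1$ and $X_x(\s+w\e_j)$, and for $Q_2$ and $X_x(\s+w\e_j+\e_{j+1})$. By \eqref{eq:count},
\begin{equation}\label{eq:compare}
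\begin{aligned}
H_0(\s+w\e_j)-H_0(\s)&=\log_R\frac{\mu_x(Q)}{\mu_x(Q_1)}+O(\varepsilon),\\
\partial_{j+1}H_0(\s+w\e_j)&=\log_R\frac{\mu_x(Q_1)}{\mu_x(Q_2)}+O(\varepsilon).
\end{aligned}
\end{equation}

Let $E=\{G\in Q_1:|Y_2(G)-Y_2(P)|\ge2\}$. If $G\in E$ and $D=\widehat G-\widehat P$, then the inequalities
\begin{equation}\label{eq:trans}
|c_j(D,y)|\le R^{-s_j-w},\qquad|c_{j+1}(D,y)|\ge R^{-s_{j+1}-1}
\end{equation}
hold at $y=x$. Recall that $\frac{d}{dy}c_j=(j+1)c_{j+1}$ and $s_j-s_{j+1}=v$. For fixed $D$, the second inequality defines at most $2r$ intervals. In each of them, the first inequality confines $y$ to an interval of length at most $2R^{-(v+w-1)}$. So the solutions of \eqref{eq:trans} meet at most $6r$ of the $R$-adic intervals $J$ of length $R^{-(v+w-1)}$. Hence the numbers
\[
q(J)=\frac{\mu^v\{G\in Q:\ \widehat G-\widehat P\text{ satisfies \eqref{eq:trans} for some }y\in J\}}{6r\,\mu^v(Q)}
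\]
have sum at most $1$. They depend only on $(x_v,P)$. Since $v$ is not exceptional, \eqref{eq:markov} gives
\begin{equation}\label{eq:E}
\frac{\mu^v(E)}{\mu^v(Q)}\le6r\Lambda\,\PP(x_{v+w-1}\,|\,x_v,P)\le6r\Lambda R^{-w+5/4}.
\end{equation}

Suppose first that $\mu^v(E)\ge\mu^v(Q_1)/2$. We use \eqref{eq:ratio} for $Q(\s^*)\subset Q_1$, and then \eqref{eq:E}, to get
\[
\log_R\frac{\mu_x(Q)}{\mu_x(Q_1)}\succeq\log_R\frac{\mu^v(Q)}{\mu^v(Q_1)}+h(\s)-h(\s^*)\succeq w-\frac32.
\]
By \eqref{eq:compare}, the premise of the implication in (iv) is false.

Suppose next that $\mu^v(E)<\mu^v(Q_1)/2$. Apply \eqref{eq:markov} with $Z=(x,Q_1)$, $Y=Y_2(P)$ and
\[
q(y)=\frac{\mu^v\{G\in Q_1:|Y_2(G)-y|\le1\}}{3\mu^v(Q_1)}.
\]
At our sample $q(Y)\ge1/6$, so $\mu_x(Q_2)/\mu_x(Q_1)\ge1/(6\Lambda)$. By \eqref{eq:compare}, the conclusion of the implication is true.

Thus $H$ satisfies (i)--(iv) with $I=c_0n/r$, which contradicts Lemma~\ref{lem:1}.
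\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:4}]
Take $R=\lceil e^{\sigma/(2n)}\rceil$ and $\eta=e^{-\sigma/(Ar)}$. If $A$ is large enough, then $e^\sigma\le R^{2n}\le2e^\sigma$, Lemma~\ref{lem:2} applies, and $\int\nu(\mathcal E_x)\,dx\le\eta^3$.

Suppose that the conclusion fails on a set of measure greater than $\eta$. On a subset of measure at least $\eta/2$ we also have $\nu(\mathcal E_x)\le\eta/4$. This subset has density at least $\eta/4$ in some interval of length $e^{-0.6\sigma}$. Inside that interval we can therefore choose points $x_1,\dots,x_K$ of the subset, at mutual distances at least $2e^{-0.99\sigma}$, with
\[
K\ge\eta e^{0.39\sigma}/16.
\]
Let $\theta_i$ be a frequency for which the conclusion fails at $x_i$, and put
\[
\xi_i=\big(\theta_i,\ \theta_i(x_i-x_1)\big)\in[-R^{2n},R^{2n}]\times[-R^n,R^n].
\]
These points are $1$-separated in the maximum norm. Indeed, if $i\ne k$ and $|\theta_i-\theta_k|\le1$, then the second coordinates differ by at least $|\theta_i||x_i-x_k|-1\ge1$.

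Restrict $\nu$ to the complement of $\mathcal E_{x_1}$, and let $\lambda$ be the image of this restriction under $P\mapsto(P(x_1),P'(x_1))$. We have
\[
\theta_iP(x_i)=\xi_i\cdot(P(x_1),P'(x_1))+O(r^3e^{-0.2\sigma}),
\]
so $|\widehat\lambda(\xi_i)|\ge\eta/2$. Let $G$ be the convolution of $\lambda$ with the uniform probability density on the centered rectangle with sides $R^{-2n}/5$ and $R^{-n}/5$. Then $|\widehat G(\xi_i)|\ge\eta/4$. By the definition of $\mathcal E_{x_1}$,
\[
\|G\|_2^2\le\|G\|_\infty=O(R^{3n-5n/2})=O(e^{\sigma/4}).
\]
The function $G$ is supported within distance $O(r^2)$ of the origin. Sobolev's inequality on the unit squares centered at the $\xi_i$, followed by Plancherel's theorem, gives
\[
K\eta^2/16\le\sum_i|\widehat G(\xi_i)|^2=O\big(\|\widehat G\|_{W^{2,2}}^2\big)=O(r^8e^{\sigma/4}).
\]
This contradicts the lower bound for $K$ when $A$ is large.
\end{proof}

We now return to the families \eqref{F1} and \eqref{F2}, and $n$ is again the index of the sequence. Fix $\gamma\in(0,1/10)$ and a compact interval $J$ of parameters. From here on, constants may depend on $\gamma$, $J$ and $g$, and $N$ is large. Put
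\[
L=L(N,t)=\frac N{\phi(N,t)},\qquad\ell=\ell(N),\qquad\Delta=\ell^{2\gamma}.
\]
There is an $\alpha\in(0,1)$ such that, uniformly for $t\in J$,
\begin{equation}\label{eq:family}
\phi(N,t)\ge N^\alpha,\qquad\log L\asymp\ell\to\infty,\qquad\partial_y\phi(y,t)\asymp1/L\quad(N\le y\le2N).
\end{equation}
We allow complex values $z$ of the parameter. For $t\in J$,
\begin{equation}\label{eq:disc}
\phi(y,z)=\phi(y,t)+o(1)\qquad(|z-t|\le N^{-2},\ N\le y\le2N).
\end{equation}
Put $\beta=\alpha/3$. The next lemma is a lower bound of the kind used in Tur\'an's power sum method.

\begin{lem}\label{lem:3}
Let $t_0\in J$, $L=L(N,t_0)$ and $k=\lceil4\log L/\Delta\rceil$. Let $y_1>y_2>\cdots$ be finitely many points of $[N,2N]$, and put $\lambda_i=\phi(y_1,t_0)-\phi(y_i,t_0)$. Suppose that $y_1-y_2\ge L^{1-\beta}$, and that $\lambda_i\ge(i-2)\Delta/2$ for all $i$. Then, for every choice of signs and every $0<\delta\le N^{-2}$,
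\[
\max_{|z-t_0|\le\delta}\Big|\sum_i\pm a_z(y_i)\Big|\ge\delta^{2k}a_{t_0}(y_1).
\]
\end{lem}

\begin{proof}
Put $\zeta=z/t_0$ in case \eqref{F2}, and $\zeta=(z/t_0)y_1^{z-t_0}$ in case \eqref{F1}. In the latter case, $\log\zeta$ is a function of $\xi=(z-t_0)\log y_1$ which tends to $\xi$ uniformly on $|\xi|\le1$ as $N\to\infty$. So in both cases $z$ is a holomorphic function of $\zeta$ on $|\zeta-1|\le1/4$, with $z-t_0=O(|\zeta-1|)$. In case \eqref{F1} we also have $z-t_0=O(1/\log N)$. On this disc, put
\[
G(\zeta)=\sum_i\pm\frac{a_z(y_i)}{a_z(y_1)},\qquad E(\zeta)=\sum_i\pm e^{-\lambda_i\zeta}.
\]
In case \eqref{F2}, $G=E$. In case \eqref{F1},
\[
y_1^z-y_i^z=\zeta\int_{y_i}^{y_1}\Big(\frac y{y_1}\Big)^{z-t_0}t_0y^{t_0-1}\,dy
=\lambda_i\zeta\Big(1+O\Big(\frac{\lambda_i}{N^{t_0}\log N}\Big)\Big),
\]
and $\lambda_i=O(N^{t_0})$. So the $i$th terms of $G$ and $E$ differ by $O(N^{-t_0}\lambda_i^2e^{-\lambda_i/2})$. In both cases, therefore,
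\begin{equation}\label{eq:GE}
G-E=O(N^{-\alpha})=O(L^{-3\beta})\qquad(|\zeta-1|\le1/4).
\end{equation}

Let $p(X)=\prod(1+X/\lambda_i)$, where the product is over the available indices $2\le i\le k+1$. By \eqref{eq:family}, $1/\lambda_2=O(L^\beta)$. For $i\ge k+2$,
\[
|p(-\lambda_i)|\le\frac{\lambda_i}{\lambda_2}\cdot\frac{(2\lambda_i/\Delta)^{k-1}}{(k-1)!}=O(L^\beta e^{\lambda_i/2}).
\]
Hence
\[
\big(p(d/d\zeta)E\big)(1)=\pm1+O(L^\beta e^{-k\Delta/4})=\pm1+o(1).
\]
The coefficients of $p$ are positive, with sum $O(2^kL^\beta)$. Moreover, $k\log k=o(\log L)$. So for some $j\le k$, the $j$th Taylor coefficient of $E$ at $1$ has modulus at least $L^{-\beta-o(1)}$. By \eqref{eq:GE} and Cauchy's inequality, the corresponding coefficient of $G$ differs from it by $O(4^kL^{-3\beta})$, and so has modulus at least $1/L$. Another use of Cauchy's inequality gives a point with $|z-t_0|\le\delta$ at which $|G|\ge(c\delta)^k/L$, for a constant $c>0$. The lemma now follows from \eqref{eq:disc}, since $\delta\le N^{-2}$ and $L\le N$.
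\end{proof}

\begin{lem}\label{lem:4}
Let $c_1=1/(8A)$, let $N^{\alpha/2}\le\sigma\le N$, and let $B$ be a set of integers in $[N,2N]$. For all $t\in J$ outside a set of measure at most $\exp(-N^{\alpha/4})$, we have
\[
\sum_{n\in B}e(\theta a_t(n))=O\big(\sigma L(N,t)\,\ell^{-1+3\gamma}\big)
\]
for every real $\theta$ such that
\begin{equation}\label{eq:range}
(1-2c_1)\sigma\le\log\big(|\theta|a_t(n)\big)\le(1-c_1)\sigma\qquad\text{for all }n\in B.
\end{equation}
\end{lem}

\begin{proof}
Put $r=\fl{\ell^{1-\gamma}}$ and $\delta=e^{-3\sigma/r}$. Then $A\le r\le\log N$ and $\sigma\ge r^A$. Cover $J$ by $O(1/\delta)$ intervals $[t_0,t_0+\delta]$ with $t_0\in J$. It suffices to show that the exceptional set has relative measure at most $e^{-\sigma/(Ar)}$ in each of them.

Fix one such interval, and let $L=L(N,t_0)$. We may assume that $B$ is nonempty, and that \eqref{eq:range} holds for some $\theta$ and some $t$ in the interval. By \eqref{eq:disc}, the function $\phi(\cdot,t_0)$ then varies by at most $\sigma/(4A)$ on $B$. In particular, $\#B\le U:=C\sigma L$ for a suitable constant $C\ge1$. Divide $B$ into \emph{cells} according to the value of $\fl{\phi(n,t_0)/\Delta}$, which we call the label of the cell. There are at most $K=\fl{\sigma/\Delta}$ cells, each with $O(\Delta L)$ elements.

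Put
\[
m_0=\lceil C_1\sigma/\ell\rceil,\qquad m=\lceil2m_0/\gamma\rceil,
\]
where the constant $C_1$ is chosen below. Give each tuple $(n_1,\dots,n_m)\in B^m$ the mass $U^{-m}$. Call a tuple \emph{spread} if it meets at least $2m_0$ cells. The other tuples have total mass at most
\begin{equation}\label{eq:crowded}
\binom K{2m_0}\Big(\frac{O(m_0\Delta L)}U\Big)^m\le\Big(\frac{C'\ell}\Delta\Big)^{\gamma m}\Big(\frac{C'\Delta}\ell\Big)^m\le\big(C''\ell^{-1+3\gamma}\big)^m.
\end{equation}

Let $Q=\max_{n\in B}a_{t_0}(n)$. To each tuple we attach the function
\[
S(x)=\frac1{2mQ}\sum_{i\in[m]}a_{t_0+\delta x}(n_i).
\]
By \eqref{eq:disc}, $|S|\le1$ on the complex disc $|x|\le(\delta N^2)^{-1}$. So its Taylor polynomial $P$ of degree $r$ belongs to $\mathcal P_r$, and
\begin{equation}\label{eq:SP}
|S(x)-P(x)|\le2(\delta N^2)^{r+1}\le e^{-2\sigma}\qquad(|x|\le1).
\end{equation}
Let $\nu$ be the image in $\mathcal P_r$ of the measure on spread tuples. We check that it satisfies the hypothesis of Theorem~\ref{thm:4}.

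A spread tuple has $m_0$ entries lying in distinct cells whose labels have the same parity. Let $q=\lceil L^{1-\beta}\rceil$, and fix the following data: the positions of these entries, their cells, their residues modulo $q$, and all the other entries. Consider two different tuples with the same data, and let $S$ and $\widetilde S$ be their functions. After equal terms are canceled, $2mQ(S-\widetilde S)$ is a sum $\sum_i\pm a_z(y_i)$ with $z=t_0+\delta x$. The points $y_i$ come in pairs. The two points of a pair lie in one cell and differ by at least $q$, and different pairs lie in nonadjacent cells. So Lemma~\ref{lem:3} applies. Since $k/r=O(\ell^{-\gamma})$, it gives
\[
\max_{|x|\le1}|S(x)-\widetilde S(x)|\ge\frac1{2m}e^{-\sigma/(4A)-6\sigma k/r}\ge e^{-\sigma/(2A)}.
\]
By \eqref{eq:SP}, the two polynomials cannot lie in one cube of side $e^{-\sigma/A}$. Summing over the data, we find that such a cube has $\nu$-mass at most
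\[
2^m(Kq/U)^{m_0}\le2^mL^{-\beta m_0}\le L^{-\beta m_0/2}\le e^{-A\sigma},
\]
provided that $C_1$ is large enough.

Now let $t=t_0+\delta x$, where $x$ lies outside the exceptional set of Theorem~\ref{thm:4}. If $\theta$ satisfies \eqref{eq:range}, then $\theta'=2mQ\theta$ satisfies $e^{0.99\sigma}\le|\theta'|\le e^\sigma$. Expanding the $m$th power, and using \eqref{eq:crowded} and \eqref{eq:SP}, we obtain
\[
\Big|\frac1U\sum_{n\in B}e(\theta a_t(n))\Big|^m\le\Big|\int e(\theta'P(x))\,d\nu(P)\Big|+O(e^{-\sigma})+\big(C''\ell^{-1+3\gamma}\big)^m.
\]
The first two terms on the right are $O(e^{-\sigma/(Ar)})$. This is at most $\ell^{-m}$, because $m\log\ell=o(\sigma/r)$. Taking $m$th roots completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
For each $N$, apply Lemma~\ref{lem:4} to all intervals of integers $B\subset[N,2N]$ and all $\sigma=N^{\alpha/2}(1+c_1)^j\le N$, $j\ge0$. There are $O(N^2\log N)$ choices. By the Borel--Cantelli lemma, almost every $t\in J$ avoids all the exceptional sets for all large $N$. Fix such a $t$.

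Let $|\theta|\le N$. Apart from $O(N/\ell(N))$ initial terms, $[N]$ is the union of the blocks $(M,2M]\cap[N]$, where $M\ge N/\ell(N)$ is a power of $2$. For these $M$,
\[
\ell(M)\ge\ell(N)-\log(N/M)\ge\ell(N)/2.
\]
Consider one block, and let $L=L(M,t)\le M^{1-\alpha}$. By \eqref{eq:family}, the quantity $\log(|\theta|a_t(n))$ increases by $\asymp1/L$ from each $n$ to the next. (The case $\theta=0$ is trivial.) We divide the block into three parts.

Where $|\theta|a_t(n)\le1$, we replace $e(\theta a_t(n))$ by $1$. The errors are bounded by a geometric series with sum $O(L)$.

There are $O(LM^{\alpha/2})=O(M^{1-\alpha/2})$ terms with $0<\log(|\theta|a_t(n))\le M^{\alpha/2}$. We estimate them trivially.

For the other terms,
\[
M^{\alpha/2}<\log(|\theta|a_t(n))\le\log N+\phi(2M,t)=O(M/L).
\]
Since $(1-2c_1)(1+c_1)\le1-c_1$, these terms split into intervals that satisfy \eqref{eq:range} for distinct values $\sigma=M^{\alpha/2}(1+c_1)^j=O(M/L)$. These values have sum $O(M/L)$. So, by Lemma~\ref{lem:4}, the intervals contribute $O(M\ell(M)^{-1+3\gamma})$.

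Summing over $M$ gives a total error $O(N\ell(N)^{-1+3\gamma})$. To finish, let $\gamma\to0$ along a sequence, and exhaust the parameter range by countably many intervals $J$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:1} and~\ref{thm:2}]
Fix $t$ as in Theorem~\ref{thm:3}, and let $\gamma>0$ be small. Put
\[
a(n)=a_t(n),\qquad b_n=\fl{a(n)},\qquad\pi_N(\theta)=\frac1N\#\{n\in[N]:|\theta|a(n)\le1\}.
\]
Since $\sum1/a(n)<\infty$, we have
\begin{equation}\label{eq:pi}
|\theta|\pi_N(\theta)=O(1/N).
\end{equation}
Theorem~\ref{thm:3} and Weyl's criterion now show that $\theta a(n)$ is uniformly distributed modulo $1$ for every $\theta\ne0$.

Next we pass to integer parts. Let $|\theta|\le1/2$, and write $e(\theta\fl y)=e(\theta y)\psi(y)$ with $\psi(y)=e(-\theta\{y\})$. Let $\psi_1(y)$ be the average of $\psi$ over $[y-1/\ell,y+1/\ell]$. Then $\psi-\psi_1=O(1/\ell)$, except within distance $1/\ell$ of the integers. By Theorem~\ref{thm:3} and the Erd\H os--Tur\'an inequality, $a(n)$ lies that close to an integer for $O(N\ell^{-1+2\gamma})$ values $n\in[N]$. The Fourier coefficients of $\psi_1$ satisfy
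\[
\widehat\psi_1(0)=1+O(|\theta|),\qquad\widehat\psi_1(k)=O\big(\min(|k|^{-1},\ell k^{-2})\big)\quad(k\ne0).
\]
The terms with $|k|>\ell^2$ contribute $O(1/\ell)$. To the others we apply Theorem~\ref{thm:3} and \eqref{eq:pi} at the frequency $\theta+k$. This gives
\begin{equation}\label{eq:floor}
\setA_{n\in[N]}e(\theta b_n)=\pi_N(\theta)+O(\ell^{-1+2\gamma})\qquad(|\theta|\le1/2).
\end{equation}

We compare the two operators
\[
A_Nf=\setA_{n\in[N]}f\circ T^{b_n},\qquad M_Nf=\setA_{n\in[N]}\setA_{k\in[b_n]}f\circ T^k.
\]
The second is a Ces\`aro mean of Birkhoff averages. So $M_Nf\to f^*$ almost everywhere for $f\in L^1$, and in norm for $f\in L^2$. The average $\setA_{k\in[b_n]}e(k\theta)$ equals $1+O(|\theta|a(n))$, and it is also $O(1/(|\theta|a(n)))$. Summing geometric series on dyadic blocks, as above, we see that the multiplier of $M_N$ is $\pi_N(\theta)+O(N^{-\alpha})$. By \eqref{eq:floor} and the spectral theorem,
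\begin{equation}\label{eq:L2}
\|A_N-M_N\|_{L^2\to L^2}=O\big(\ell(N)^{-1+2\gamma}\big).
\end{equation}
Hence $(b_n)$ is ergodic, and Theorem~\ref{thm:2}(a) is proved.

The norm of $A_N-M_N$ on $L^1$ is at most $2$. By interpolation, for $1<p\le2$,
\[
\|A_Nf-M_Nf\|_p^p=O\big(\ell(N)^{-2(p-1)(1-2\gamma)}\|f\|_p^p\big).
\]
Suppose that $\ell(N)\ge\eta(\log N)^b$ and $1+\frac1{2b}<p\le2$. This covers Theorem~\ref{thm:2}(b), and also Theorem~\ref{thm:1}, where $b=1$. Larger values of $p$ follow by inclusion. For small $\gamma$ and any $\rho>1$, the last bound is summable along $N_k=\fl{\rho^k}$. So $A_{N_k}f\to f^*$ almost everywhere. If $f\ge0$ and $N_k\le N\le N_{k+1}$, then
\[
\frac{N_k}{N_{k+1}}A_{N_k}f\le A_Nf\le\frac{N_{k+1}}{N_k}A_{N_{k+1}}f.
\]
Letting $\rho\to1$ along a sequence gives $A_Nf\to f^*$ almost everywhere. The general case follows by linearity.
\end{proof}

Mondal, Roy and Wierdl \cite{MRW} also treat logarithmic averages. They prove strong sweeping out when $a_{n+1}/a_n\ge1+(\log\log\log n)^{-b}$ with $b<1$. For these averages, our positive result extends to faster sequences.

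\begin{cor}
Let $g$ be admissible, with $g(y)\le y/(\log y)^\eta$ for some $\eta>0$ and all large $y$. Then, for almost every $t>0$, in every system and for every $f\in L^p$ with $p>3/2$,
\[
\setA^{1/n}_{n\in[N]}f\big(T^{\fl{e^{tg(n)}}}x\big)\to f^*(x)\qquad\text{for almost every }x.
\]
\end{cor}

\begin{proof}
By partial summation,
\[
\sum_{n\in[N]}\frac1n f\circ T^{b_n}=A_Nf+\sum_{n<N}\frac{A_nf}{n+1}.
\]
Thus the logarithmic average is a convex combination of the $A_nf$. The same combination of the $M_nf$ converges to $f^*$ almost everywhere. Since $\ell(n)\ge\eta\log\log n$, it follows from \eqref{eq:L2} that the difference of the two combinations has norm $O((\log\log N)^{-1+2\gamma})$ on $L^2$. We now interpolate and argue as above, with $N_k=\fl{\exp(\rho^k)}$.
\end{proof}

\section{Open Problems}

Our method does not identify any particular good parameter.

\begin{problem}
Is $\fl{\exp(\sqrt n)}$ ergodic? Is the exceptional set in Theorem~\ref{thm:1} empty?
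\end{problem}

The restriction $p>3/2$ comes from the size of the saving in Theorem~\ref{thm:3}. A saving of every power of $\log N$ would remove it.

\begin{problem}
Does Theorem~\ref{thm:1} hold for all $p>1$?
\end{problem}

Two ranges of growth remain open. The first lies between \cite{DMW} and Theorem~\ref{thm:1}. The second lies between Theorem~\ref{thm:2}(b) and the random sequences of \cite{JLW}.

\begin{problem}
Let $g(y)=(\log y)^c$ with $c\ge8/7$, or let $g(y)=y/(\log y)^c$ with $c>1$. Is $\fl{e^{tg(n)}}$ pointwise good for $L^2$ for almost every $t>0$?
\end{problem}

\end{document}
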